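\documentclass{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\def\a{\alpha}\def\e{\epsilon}\def\g{\mathfrak g}\def\fu{\mathfrak u}
\def\<{\langle}\def\>{\rangle}\def\x{\times}
\newcommand{\tE}{\tilde E}\newcommand{\tF}{\tilde F}
\newcommand{\cU}{\check U}\newcommand{\cG}{\check G}\newcommand{\hZ}{\hat Z}
\newcommand{\BT}{\mathbb T}\newcommand{\BX}{\mathbb X}\newcommand{\BK}{\mathbb K}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BV}{\mathbb V}
\newcommand{\sR}{\mathsf R}\newcommand{\sS}{\mathsf S}\newcommand{\sP}{\mathsf P}
\newcommand{\sM}{\mathsf M}\newcommand{\sZ}{\mathsf Z}
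\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}\newcommand{\CQ}{\mathcal Q}\newcommand{\CW}{\mathcal W}
\newcommand{\CK}{\mathcal K}\newcommand{\CH}{\mathcal H}\newcommand{\CC}{\mathcal C}
\newcommand{\HC}{\mathsf{HC}}\newcommand{\SB}{\mathsf{SB}}\newcommand{\St}{\mathsf{St}}
\newcommand{\Hilt}{\textnormal{HCTilt}}\newcommand{\Mod}{\textnormal{-mod}}
\newcommand{\pr}{\mathsf{pr}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ch}{ch}

\title[Quantum Harish-Chandra bimodules in arbitrary characteristic]{Quantum Harish-Chandra bimodules and the multiplicative Steinberg variety in arbitrary characteristic}
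\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular principal block of quantum Harish-Chandra bimodules at a root of unity is monoidally derived equivalent to equivariant coherent sheaves on the completed multiplicative Steinberg variety. The ground field may have any characteristic, and the order of the root of unity may be even. This proves a conjecture of Vu, without its hypothesis on the characteristic. We also treat singular and non-integral blocks, compare the principal block with affine Soergel bimodules, and deduce new cases of the modular Bezrukavnikov equivalence.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\g$ be a semisimple Lie algebra with weight lattice $P$, root lattice $Q$, Weyl group $W$ and Coxeter number $h$. Let $k$ be an algebraically closed field of characteristic $p\geq0$, and let $\e\in k$ be a root of unity of order $\ell$. The reflection equation algebra is an algebra in the category of rational representations of Lusztig's quantum group at $\e$. Its finitely generated modules in that category are the {\it quantum Harish-Chandra bimodules} \cite{BBJ}. Completing at two characters of the Harish-Chandra center gives the blocks $\HC_\e(\theta,\theta')$. The principal block $\HC_\e(0,0)$ belongs to the character of the trivial module.

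For $k=\BC$ and $\ell>h$ odd and prime to $|P/Q|$, Vu \cite[Theorems 1.5 and 1.6]{Vu} constructed monoidal equivalences
\[K^b(\SB)\cong D^b(\HC_\e(0,0))\cong D^b\Coh^G(\St^\wedge),\]
where $\SB$ is a category of affine Soergel bimodules and $\St^\wedge$ is the completed Steinberg variety of $\g$. He conjectured that the second equivalence holds in good positive characteristic and for large $\ell$, with the multiplicative Steinberg variety in place of $\St$ \cite[Conjecture 1.7]{Vu}. He also left open the even orders and the other blocks. For enveloping algebras in characteristic $p>h$, the analogous equivalence is due to Bezrukavnikov--Riche \cite{BR3} and Losev \cite{Lo}.

To state our results, fix a root of $\e$ so that $\e^{(\lambda,\mu)}$ is defined for $\lambda,\mu\in P$; short roots have square length $2$. Let $\ell_\a$ be the order of $\e^{(\a,\a)}$. The vectors $\a^*=\ell_\a\a$ form a root system, with root and weight lattices $Q^*\subset P^*\subset P$. Let $G$ be the simply connected group over $k$ with this root system. Let $\cG$ be its central quotient with character lattice
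\[\BX=\{\nu\in P\mid \e^{2(\nu,\mu)}=1\text{ for all }\mu\in P\}.\]
In the setting of \cite{Vu}, $\cG=G$ is the simply connected group of $\g$. Let $\tilde G\to G$ be the multiplicative Grothendieck--Springer resolution and put $\St_m=\tilde G\x_G\tilde G$. In the next three statements, $\wedge$ denotes base change to the completion of $k[G]^G$ at $1$.

\begin{Thm}[Theorem \ref{thm: main}]\label{thm: A}
Let $p$ be arbitrary, and assume that the weight $0$ is regular:
\begin{equation}\label{eq: regular}
\<\rho,\a^\vee\><\ell_\a\qquad\text{for all positive roots }\a.
\end{equation}
There is an equivalence of monoidal triangulated categories
\[D^b(\HC_\e(0,0))\cong D^b\Coh^{\cG}(\St_m^\wedge).\]
Moreover, $\tilde G^\wedge$ has an equivariant tilting generator, with endomorphism algebra $A^{op}$, such that $\HC_\e(0,0)\cong(A\otimes_{k[G^\wedge]}A^{op})\Mod^{\cG}$ as monoidal abelian categories.
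\end{Thm}

For odd $\ell$, prime to $3$ in type $G_2$, condition \eqref{eq: regular} says that $\ell\geq h$. So Theorem \ref{thm: A} contains Vu's conjecture.

{\bf Affine Soergel bimodules:} Let $\SB_m$ be the multiplicative version of Abe's category of Soergel bimodules for $W\ltimes\BX$, see Section \ref{ssec: SB}. In the setting of \cite{Vu}, the exponential map identifies it with $\SB$. Let $\Hilt_\e(0,0)\subset\HC_\e(0,0)$ consist of the direct summands of bimodules induced from tilting modules.

\begin{Thm}[Theorem \ref{thm: Soergel}]\label{thm: B}
Let $p$ be arbitrary and assume \eqref{eq: regular}. If $\g$ has a factor of type $E_8$, assume also that the order of $\e^2$ is not $30$. There are monoidal equivalences
\[\SB_m\cong\Hilt_\e(0,0),\qquad K^b(\SB_m)\cong D^b(\HC_\e(0,0)).\]
\end{Thm}

Taking for $\ell$ a large prime, we get $K^b(\SB_m)\cong D^b\Coh^G(\St_m^\wedge)$ for every simply connected $G$ in every characteristic. Combined with \cite{BR2}, this gives the application anticipated in \cite{Vu}.

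\begin{Cor}\label{cor: C}
Let $k=\overline{\mathbb F}_p$, let $G$ be simply connected, and let $G^\vee$ be its Langlands dual group. Assume that $p\nmid|P/Q|$ and that, for each simple factor of $G^\vee$, $p$ exceeds the following bound:
\[\begin{array}{ccccccccc}A_n&B_n&C_n&D_n&E_6&E_7&E_8&F_4&G_2\\ \hline 1&n&2&2&3&19&31&3&3\end{array}\]
Then $D^b\Coh^G(\St_m^\wedge)$ is monoidally equivalent to the completed monodromic category $\mathsf D^\wedge_{\mathrm{I_u},\mathrm{I_u}}$ of $k$-sheaves on the extended affine flag variety of $G^\vee$, as defined in \cite{BR2}.
\end{Cor}

In \cite{BR3} this equivalence is proved under assumptions that include $p>h$, and it is predicted for good $p$. The corollary covers, for example, $SL_n$ for all $p\nmid n$ and the spin groups for all odd $p$.

{\bf Other blocks:} For a parabolic subgroup $\sP$ of a reductive group $L$, put $\tilde L_\sP=L\x^\sP\sP$.

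\begin{Thm}[Theorem \ref{thm: main} and Proposition \ref{prop: all blocks}]\label{thm: D}
Let $p$ be arbitrary. Let $\ell>1$ be odd and prime to $|P/Q|$ and to the bad primes of $\g$, and choose the root of $\e$ so that $\e^{\ell(P,P)}=1$. For every nonzero block $\HC_\e(\theta,\theta')$ there are a semisimple element $g_0\in G$ with centralizer $L$, parabolic subgroups $\sP,\sP'\subset L$, and an equivalence
\[D^b(\HC_\e(\theta,\theta'))\cong D^b\Coh^L\big((\tilde L_\sP\x_L\tilde L_{\sP'})^\wedge\big),\]
where $k[L]^L$ is completed at $g_0$. These equivalences take derived tensor products to convolutions.
\end{Thm}

\subsection{Ideas of proof}
The proof in \cite{Vu} uses Poisson geometry in characteristic $0$ and the tilting bundle of \cite{BM}. The derived localization theorem for quantum groups, as used in \cite{Ta,Si}, is over $\BC$ and requires $\ell$ to be a prime power outside type $A$. We use none of these.

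First, the most singular block is the category of equivariant coherent sheaves on $G^\wedge$. Morita theory then describes the other blocks by equivariant algebras $A_\lambda$, and deformed Verma modules become vector bundles on $\tilde G^\wedge$ with an action of $A_\lambda$. This use of the most singular block goes back to \cite{BMR}.

Second, these bundles are tilting generators because $A_\lambda$ is Calabi--Yau and the Grothendieck--Springer map is small. Here we adapt the method of Bridgeland--King--Reid \cite{BKR} and Van den Bergh \cite{VdB}. It needs no vanishing theorem, and this is why $p$ plays no role.

Finally, we pass to Soergel bimodules by restricting to a Steinberg section, following \cite{BR1,BR2,Vu}. We prove generation in category $O$; the comparison of bimodules with category $O$ is modelled on \cite{Lo}.

\subsection{Further directions}
When $\ell$ is not as in Theorem \ref{thm: D}, some blocks remain open. We need a base point (Definition \ref{defi: base}) to construct $A_\lambda$, and an admissible weight (Definition \ref{defi: adm}) to find a commutative model for it. The $E_8$ exception in Theorem \ref{thm: B} occurs because one wall of the alcove then has no weight in its interior. The bounds in Corollary \ref{cor: C} all come from \cite{BR2}.

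\subsection{Outline}
Sections 2 and 3 treat the quantum group and its completions. Section 4 constructs the algebras $A_\lambda$, and Section 5 the vector bundles. Theorems \ref{thm: A} and \ref{thm: D} are proved in Section 6. Theorem \ref{thm: B} and Corollary \ref{cor: C} are proved in Section 7.

\section{Set up}

Let $\a_i$, $\omega_i$ and $(a_{ij})$ be the simple roots, the fundamental weights and the Cartan matrix. We always assume that $\ell_i:=\ell_{\a_i}\geq\max\{2,1-a_{ij}\}$ for all $i,j$. This follows from \eqref{eq: regular}, applied to $\a_i$ and $s_j\a_i$. Put $n=\dim\g$ and $d=\prod_{\a>0}\ell_\a$. Note that $\BX\cap Q=Q^*$.

Let $\BT=\Spec k[K^{2\nu}]_{\nu\in P}$. For $\lambda\in P$ let $t_\lambda\in\BT$ be the point $K^{2\nu}\mapsto\e^{2(\nu,\lambda)}$. These points form a finite group $t_P\cong P/\BX$. The dot action of $W$ on $\BT$ is $w\bullet t=w(tt_\rho)t_{-\rho}$. We identify the maximal torus $T\subset G$ with $\Spec k[K^{2\nu}]_{\nu\in P^*}$, so that $K^{-2\nu}$ is the character $\nu$. The map $\BT\to T$ is \'etale with kernel $t_Q$, and it takes the dot action to the usual one. The image $z_\lambda$ of $t_\lambda$ is central in $G$.

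\subsection{The even subalgebra}
We use the forms introduced in \cite{LTV}; see also \cite[\S\S2--4]{Vu}. Let $\cU$ be the twisted Lusztig form at $\e$. Let $H=U_\e^{ev}(\g)$ be the even form, generated by $\tE_i,\tF_i$ and the group-like elements $K^{2\nu}$, $\nu\in P$. Its coproduct satisfies
\begin{equation}\label{eq: coproduct}
\Delta\tE_i=1\otimes\tE_i+\tE_i\otimes K^{-\gamma(\a_i)},\qquad \Delta\tF_i=1\otimes\tF_i+\tF_i\otimes K^{-\kappa(\a_i)},
\end{equation}
where $\gamma,\kappa:Q\to2P$ are linear, $\gamma+\kappa=2$ and $(\gamma(\a_i),\a_i)=(\a_i,\a_i)$. The following results of \cite{LTV} hold over any field.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Lemma 3.10, Proposition 10.7.) We have $H=H^<\otimes k[\BT]\otimes H^>$, with PBW bases in the root vectors $\tF_\a$ and $\tE_\a$. The De Concini--Kac filtration degenerates $H$ to a twisted polynomial algebra in $n$ variables, with the $K$'s inverted. Consequently $H$ is Noetherian of global dimension at most $n$.
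\item\label{F2} (Propositions 3.11 and 7.32, \S9.) The inclusion of integral forms and the adjoint action specialize to a Hopf map $\iota:H\to\cU$ and an action of $\cU$ on $H$. The locally finite part $U\subset H$ is the reflection equation algebra. It has a good filtration, and $H$ is its localization at the $K^{-2\omega_i}$.
\item\label{F3} (\S5.) The twisted quantum Frobenius map is a Hopf surjection $\cU\to\operatorname{Dist}(G)$.
\item\label{F4} (Proposition 6.10.) The elements $\tE_\a^{\ell_\a}$, $\tF_\a^{\ell_\a}$ and $K^{2\nu}$, $\nu\in P^*$, generate a central subalgebra $Z_{Fr}$. It is $\cU$-equivariantly isomorphic to the ring of functions on the open cell $G_0=N_-TN_+$, with the conjugation action. The elements $\tE_\a^{\ell_\a}K^{\gamma(\a^*)}$ and $\tF_\a^{\ell_\a}K^{\kappa(\a^*)}$ are coordinates on $N_-$ and $N_+$, and $T$ is identified as above.
\item\label{F5} (Theorem 9.30.) The algebra $\CW=H^{\cU}$ is central. The Harish-Chandra projection identifies it with $k[\BT]^{W\bullet}$.
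\end{enumerate}
In particular $k[G]\subset U$ and $H=U\otimes_{k[G]}k[G_0]$. The $\tE_\a^{\ell_\a}$ generate the ideal of $B=TN_+$ in $G_0$. We write $\check B,\check T$ for the images of $B,T$ in $\cG$.

Let $\tau_\lambda$ be the automorphism of $Z_{Fr}$ that fixes $\tE_\a^{\ell_\a},\tF_\a^{\ell_\a}$ and multiplies $K^{2\nu}$ by $\e^{2(\nu,\lambda)}$. It depends only on $z_\lambda$. Since $\gamma+\kappa=2$, it rescales the two coordinates attached to $\a^*$ by mutually inverse scalars, which are multiplicative in $\a^*$. So $\tau_\lambda$ is the pullback along $g\mapsto z_\lambda cgc^{-1}$ for some $c\in T$. Put
\[\fu=H/(\tE_\a^{\ell_\a},\ \tF_\a^{\ell_\a},\ K^{2\nu}-1\mid\a>0,\ \nu\in\BX).\]
This is the product of the fibers of $H$ at the points $z_\lambda$. It acts on rational $\cU$-modules through $\iota$.

\begin{Lem}\label{lem: Hopf}
(a) $Z_{Fr}$ is a Hopf subalgebra, $T$ is a subgroup of $\Spec Z_{Fr}$, and $\fu$ is a Hopf algebra.

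\noindent(b) If $v$ has weight $\lambda$ in a rational module and $f\in Z_{Fr}$, then $\sum\iota(f_{(1)})v\otimes f_{(2)}=v\otimes\tau_\lambda(f)$.

\noindent(c) For a rational $\cU$-module $M$, the invariants $M^\fu$ form a submodule. The modules with $M=M^\fu$ form the monoidal category $\Rep(\cG)$. The same holds for $\cU^\geq$, $\fu^\geq$ and $\check B$.
\end{Lem}
\begin{proof}
The inclusion $\Delta Z_{Fr}\subset Z_{Fr}\otimes Z_{Fr}$ says that certain structure constants in the PBW basis vanish. They come from a localization of the $\ell$-th cyclotomic ring, so we may check this over $\BC$. There $Z_{Fr}$ is generated as a Poisson algebra by $\tE_i^{\ell_i}$, $\tF_i^{\ell_i}$ and $k[T]$ \cite[\S10]{LTV}. The inclusion holds for these elements by the quantum binomial formula, and $\Delta$ respects the bracket.

Now let $f=\tE_\a^{\ell_\a}$. By \eqref{eq: coproduct}, the first tensor factors of $\Delta f-1\otimes f$ are elements of positive degree in $Z_{Fr}\cap H^>$. They vanish on $T$ and are killed by $\iota$. The same holds for $\tF_\a^{\ell_\a}$, and (a), (b) follow.

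The first claim of (c) holds because $\iota(H)$ is stable under $\ad\cU$, and $\iota(H^\geq)$ under $\ad\cU^\geq$. By \cite[35.1.7, 35.1.8]{Lu}, the Frobenius map on $\cU^>$ has a section whose image is generated by the $\tE_i^{(j\ell_i)}$. The other divided powers are multiples of $\tE_i$. So its kernel is generated by the $\tE_i$, and similarly for $\cU^<$. Also, $k[\BT]$ acts trivially exactly when all weights lie in $\BX$. The remaining claims follow from the triangular decomposition.
\end{proof}

Call a finite projective algebra $A$ over a commutative ring $Z$ {\it symmetric} if $\Hom_Z(A,Z)\cong A$ as bimodules. This property is preserved by base change, by passing to direct factors and by $Z$-linear Morita equivalence. For the usual De Concini--Kac algebra, the next lemma is in \cite{BGS}.

\begin{Lem}\label{lem: symmetric}
$H$ is symmetric over $Z_{Fr}$.
\end{Lem}
\begin{proof}
The variety $G_0$ is smooth with trivial canonical bundle. So $\Hom_{Z_{Fr}}(H,Z_{Fr})[n]$ is the rigid dualizing complex of $H$ \cite[\S5]{Ye}. For a Noetherian affine PI Hopf algebra, this complex is a shift of the regular bimodule twisted by $S^2\xi$, where $S$ is the antipode and $\xi(x)=\sum\chi(x_{(1)})x_{(2)}$ for an algebra character $\chi$ \cite[Theorems 0.2 and 0.3, \S6.2]{BZ}.

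By \eqref{eq: coproduct}, $S^2$ is conjugation by $K^{-2\rho}$, hence inner. The character $\chi$ kills $\tE_i$ and $\tF_i$, because conjugation by $K^{2\omega_i}$ rescales them nontrivially. So $\chi$ is a point of $\BT$. The two actions of the center of $H$ on $\Hom_{Z_{Fr}}(H,Z_{Fr})$ agree, so $\xi$ fixes $\CW$. By \ref{F5}, $\chi t\in W\bullet t$ for all $t\in\BT$. Since $\BT$ is irreducible, translation by $\chi$ equals the dot action of a single $w$. Thus $w=1$, $\chi=1$ and $\xi$ is the identity.
\end{proof}

\subsection{Baby Verma modules}
Let $t$ be a point of $\BT$ over a field $k'\supset k$. The baby Verma module $\sZ(t)=H/(\tF_\a^{\ell_\a})\otimes_{H^\geq}k'_t$ has dimension $d$. The following lemma is a variant of a result of \cite{DK}.

\begin{Lem}\label{lem: simple}
If $W\bullet t\cap t\,t_Q=\{t\}$, then $\sZ(t)$ is absolutely simple.
\end{Lem}
\begin{proof}
We may assume that $k'$ is algebraically closed. The module is $Q$-graded, with character $\chi=\prod_{\a>0}(1-e^{-\a^*})/(1-e^{-\a})$. A graded composition factor of top degree $-\beta$ is the shifted simple quotient of $\sZ(tt_{-\beta})$. The action of $\CW$ shows that $tt_{-\beta}\in W\bullet t$, so $\beta\in Q^*$. Thus all factors are shifts of one module, and $\chi$ is divisible by the polynomial $f\in\BZ[Q^*]$ that records these shifts.

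Consider the zero set of $f$ in $\Hom(Q,\BC^\x)$. It is a union of irreducible divisors of the form $\{e^\a=\zeta\}$ with $\zeta^{\ell_\a}=1$. It is stable under $\Hom(Q/Q^*,\BC^\x)$. As $\a$ has order $\ell_\a$ in $Q/Q^*$, this group moves each such divisor to $\{e^\a=1\}$, on which $\chi$ does not vanish identically. So $f$ has no zeros, $f=1$, and $\sZ(t)$ is graded simple. The common kernel of the $\tE_i$ is graded, hence is the top line. Every nonzero submodule meets this kernel, so $\sZ(t)$ is simple.
\end{proof}

\section{Completion}

\begin{defi}\label{defi: base}
A {\it base point} is a point $t_0\in\BT(k)$ such that $W\bullet t_0\cap t_0t_P=\{t_0\}$.
\end{defi}

Fix a base point $t_0$. Let $W_0\subset W$ be its stabilizer and $g_0\in T$ its image. The definition implies that
\begin{equation}\label{eq: base}
w(g_0)=g_0z_\lambda\quad\Longrightarrow\quad w\in W_0\ \text{ and }\ z_\lambda=1.
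\end{equation}
Let $\theta_\lambda\in\Spec\CW$ be the image of $t_0t_\lambda$. Then $\theta_\lambda=\theta_\mu$ exactly when $\lambda,\mu$ lie in one orbit of $W_{ext}:=W_0\ltimes\BX$, acting on $P$ without a shift. Let $W_\lambda=\{w\in W_0\mid w\lambda-\lambda\in\BX\}$ be the stabilizer of $t_0t_\lambda$.

\begin{Ex}\label{ex: integral}
The point $t_0=t_{-\rho}$ is always a base point, with $W_0=W$ and $g_0$ central. The $\theta_\lambda$ are then all the integral characters, and $\theta_\rho=\theta_{-\rho}$ is the character of the trivial module.
\end{Ex}

Let $\sR$ be the completed local ring of $\BT$ at $t_0$, which is also that of $T$ at $g_0$. Let $\BK$ be its fraction field. We write $\eta$ for the tautological $\BK$-point of $\BT$ and for its images. The completion of $k[G]^G$ at $g_0$ is $\sS=\sR^{W_0}$. Translation by $t_\lambda$ identifies the completion of $\CW$ at $\theta_\lambda$ with $\sR^{W_\lambda}$. Put
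\[\hZ=k[G]\otimes_{k[G]^G}\sS,\quad G^\wedge=\Spec\hZ,\quad C_\lambda=\hZ\otimes_\sS\sR^{W_\lambda},\quad U_\lambda=U\otimes_\CW\sR^{W_\lambda}.\]
We make $U_\lambda$ a $C_\lambda$-algebra by letting $f\in k[G]$ act as $\tau_\lambda^{-1}(f)$. As a $\hZ$-algebra it depends only on $\theta_\lambda$. Since $\CW$ is finite over $k[G]^G$, it is a direct factor of the corresponding base change of $U$ to $\hZ$.

\begin{Lem}\label{lem: fibers}
(a) The fiber $U_\lambda\otimes_{C_\lambda}\BK$ at $\eta$ is $\End_\BK\sZ(\eta t_\lambda)$.

\noindent(b) The fiber of $U_0$ at $g_0$ is $\End_k\sZ(t_0)$.
\end{Lem}
\begin{proof}
Over $T\subset G_0$ the algebras $U$ and $H$ agree, and $H$ is free of rank $d^2[Q:Q^*]$ over $Z_{Fr}$. Its fiber at $\eta z_\lambda$ acts on the modules $\sZ(\eta t_\mu)$, $\mu\in(\lambda+Q)/Q^*$. They are absolutely simple by Lemma \ref{lem: simple}, and $\CW$ acts on them by distinct characters. By dimension, the fiber is the product of their endomorphism algebras. This gives (a).

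For $\lambda=0$, only $\mu\in Q^*$ has $\theta_\mu=\theta_0$. So the free $\sR$-module $U_0\otimes_{\hZ}\sR$ has rank $d^2$. Its special fiber surjects onto $\End_k\sZ(t_0)$ by Lemma \ref{lem: simple}, which gives (b).
\end{proof}

\begin{Lem}\label{lem: generator}
Some finite dimensional rational $\cU$-module $V$ is a projective generator for $\fu$.
\end{Lem}
\begin{proof}
By Lemma \ref{lem: fibers}(b) for the base point $t_{-\rho}$, the direct factor of $\fu$ with this character of $\CW$ is a matrix algebra. So a Weyl module $V_0$ with highest weight in $-\rho+Q^*$ is projective over $\fu$. Every simple $\fu$-module $M$ is the simple quotient of some $\sZ(t_\lambda)$. Hence we can choose a finite sum $V_1$ of Weyl modules having each $M$ as a composition factor. Put $V=V_1\otimes V_0^*\otimes V_0$. It is filtered by the projective modules $M\otimes V_0^*\otimes V_0$, so it is their direct sum, and it surjects onto each $M$.
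\end{proof}

We fix such a module $V$ for the rest of the paper.

\begin{Lem}\label{lem: support}
(a) $U$ is finite projective over $k[G]$. Hence $U_\lambda$ is finite projective over $\hZ$.

\noindent(b) Every nonempty closed $G$-stable subset of $G^\wedge$ contains $g_0$.

\noindent(c) A nonzero finitely generated right $U_\lambda$-module in $\Rep(\cU)$ has a nonzero fiber at $g_0$.
\end{Lem}
\begin{proof}
Let $M$ be a right $k[G]$-module in $\Rep(\cU)$. By Lemma \ref{lem: Hopf}(c), $M^\flat=\Hom_\fu(V,M)$ is a $G$-equivariant quasi-coherent sheaf on $G$. As a $k[G]$-module, each of $M,M^\flat$ is a direct summand of a finite sum of copies of the other.

(a) The sheaf $U^\flat$ is locally free of finite rank on $G_0$, and the conjugates of $G_0$ cover $G$.

(b) Suppose that a $G$-stable ideal has no zero on the closed conjugacy class of $g_0$. By geometric reductivity it contains an invariant that does not vanish at $g_0$. This is a unit of the local ring $\hZ^G=\sS$.

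(c) The modules $M$ and $M^\flat$ have the same support. It is $G$-stable, since $\tau_\lambda$ normalizes the action of $G$. Now apply (b).
\end{proof}

\section{Quantum Harish-Chandra bimodules}

\subsection{Blocks}
For a rational module $V'$, the formula
\begin{equation}\label{eq: left action}
x(v\otimes x')=\textstyle\sum\iota(x_{(1)})v\otimes x_{(2)}x'
\end{equation}
makes $V'\otimes H$ an equivariant $H$-bimodule, on which $\iota(x)$ acts as $m\mapsto\sum x_{(1)}mS(x_{(2)})$. Its rational part $V'\otimes U\cong U\otimes V'$ is a $U$-subbimodule. Equivariant right module maps between such objects are bimodule maps \cite[\S7.1]{Vu}. An arbitrary right $U$-module $M$ in $\Rep(\cU)$ is functorially the cokernel of $M\otimes U\otimes U\to M\otimes U$, so it inherits a left action. This presentation replaces the projective ones of \cite{Vu}, which are not available for $p>0$.

Let $M$ be a finitely generated right $U_\mu$-module in $\Rep(\cU)$. By Lemma \ref{lem: Hopf}(b), $fm=m\tau_\beta(f)$ for $f\in k[G]$ and $m$ of weight $\beta$. So the left action of $\CW$ factors through a finite $\sS$-algebra. Thus $M$ is a finite direct sum of left $U_\lambda$-modules $\pr_\lambda M$, one for each character $\theta_\lambda$.

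\begin{defi}
Let $\HC_{\lambda,\mu}$ be the category of such $M$ with $M=\pr_\lambda M$. We write $\star$ for the tensor product over $U_\mu$.
\end{defi}

This is the block $\HC_\e(\theta_\lambda,\theta_\mu)$ of \cite{Vu}. It is abelian by Lemma \ref{lem: support}(a). By \eqref{eq: base}, the weights $\beta$ of its objects satisfy $z_\beta=z_{\lambda-\mu}$. Hence the left and right actions of $\hZ$ on them agree.

\begin{Prop}\label{prop: base block}
The functor $\CF\mapsto\CF\otimes_{\hZ}U_0$ is a monoidal equivalence $\Coh^{\cG}(G^\wedge)\to\HC_{0,0}$, with inverse $M\mapsto M^\fu$.
\end{Prop}
\begin{proof}
By \eqref{eq: left action}, $U$ commutes with $\fu$-invariant vectors. So the first functor lands in $\HC_{0,0}$ and is monoidal. By Lemma \ref{lem: support}, it suffices to show that the maps $\CF\to(\CF\otimes_{\hZ}U_0)^\fu$ and $M^\fu\otimes_{\hZ}U_0\to M$ are isomorphisms after localizing at $g_0$. There $U_0$ is an Azumaya algebra, by Lemma \ref{lem: fibers}(b). Also $U=H$ there, so the invariants of the adjoint action of $\fu$ form the centralizer of $U_0$. Taking centralizers is an equivalence from bimodules over an Azumaya algebra to modules over its center, and this proves the claim.
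\end{proof}

\subsection{The algebras $A_\lambda$}
Put
\[\CP_\lambda=\pr_\lambda(V^*\otimes U_0)\in\HC_{\lambda,0},\qquad\CQ_\lambda=\pr_0(V\otimes U_\lambda)\in\HC_{0,\lambda}.\]
The evaluation and coevaluation of $V$ induce maps $\CP_\lambda\star\CQ_\lambda\to U_\lambda$ and $U_0\to\CQ_\lambda\star\CP_\lambda$ satisfying the triangle identities. So $\CP_\lambda$ is a projective left $U_\lambda$-module with dual $\CQ_\lambda$, and $\CQ_\lambda\star\CP_\lambda=\End_{U_\lambda}(\CP_\lambda)^{op}$. By Proposition \ref{prop: base block},
\[\CQ_\lambda\star\CP_\lambda=A_\lambda\otimes_{\hZ}U_0,\qquad\text{where }A_\lambda:=(\CQ_\lambda\star\CP_\lambda)^\fu.\]
Here $A_\lambda$ is a $\cG$-equivariant $C_\lambda$-algebra. It is finite projective over $\hZ$, because $\CQ_\lambda\star\CP_\lambda$ is a summand of $V\otimes V^*\otimes U_0$. As a $\hZ$-algebra it depends only on $\theta_0$ and $\theta_\lambda$.

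\begin{Prop}\label{prop: Morita}
(a) The bimodules $\CP_\lambda,\CQ_\lambda$ give a $C_\lambda$-linear Morita equivalence between $U_\lambda$ and $A_\lambda\otimes_{\hZ}U_0$.

\noindent(b) The functors $M\mapsto(\CQ_\lambda\star M\star\CP_\mu)^\fu$ are equivalences
\[\HC_{\lambda,\mu}\cong(A_\lambda\otimes_{\hZ}A_\mu^{op})\Mod^{\cG}\]
that take $\star$ to the tensor product of bimodules.

\noindent(c) The completion $\hat A_\lambda$ of $A_\lambda$ at $g_0\in G^\wedge$ is symmetric over $\hat\CO_{G,g_0}$ and has global dimension at most $n$.
\end{Prop}
\begin{proof}
(a) Let $I\subset U_\lambda$ be the image of the evaluation map; we must show that $I=U_\lambda$. Otherwise, by Lemma \ref{lem: support}(c), the fiber of $U_\lambda/I$ at $g_0$ has a simple module $M$. Since $\CQ_\lambda=\CQ_\lambda I$, we get $\pr_0(V\otimes M)=\CQ_\lambda\star M=0$.

On the other hand, $M$ is an $H$-module on which $Z_{Fr}$ acts through $g_0z_\lambda$. By Lemma \ref{lem: Hopf}(a), $Z_{Fr}$ acts on $\sZ(t_0)\otimes M^*$ through $z_{-\lambda}$, so this is a nonzero $\fu$-module. Hence
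\[\Hom_H(V\otimes M,\sZ(t_0))=\Hom_\fu(V,\sZ(t_0)\otimes M^*)\neq0,\]
a contradiction.

(b) All maps in (a) are $\cU$-linear. So $M\mapsto\CQ_\lambda\star M\star\CP_\mu$ identifies $\HC_{\lambda,\mu}$ with the category of bimodules in $\HC_{0,0}$ over the algebras $\CQ_\lambda\star\CP_\lambda$ and $\CQ_\mu\star\CP_\mu$, compatibly with tensor products. Now apply Proposition \ref{prop: base block}.

(c) The completion of $U_0$ is a matrix algebra. So by (a), $\hat A_\lambda$ is Morita equivalent to a direct factor of the completion of $H$ at $g_0z_\lambda$. Apply Lemma \ref{lem: symmetric} and \ref{F1}.
\end{proof}

\section{Quantum category O}

Let $\pi:H^\geq\to k[\BT]\to\sR$ be the projection that kills the $\tE_i$.

\begin{defi}
The category $O$ consists of finitely generated $H\otimes\sR$-modules $M$ with an $\sR$-linear rational action of $\cU^\geq$, such that $H\otimes M\to M$ is $\cU^\geq$-linear and
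\begin{equation}\label{eq: O}
xm=\textstyle\sum\pi(x_{(2)})\,\iota(x_{(1)})\cdot m\qquad(x\in H^\geq,\ m\in M).
\end{equation}
\end{defi}

For any rational $\cU^\geq$-module $N$ over $\sR$, formula \eqref{eq: O} defines an action of $H^\geq$. This action is $\cU^\geq$-linear, because $\pi$ is $\ad\cU^\geq$-invariant. So $\cU^\geq$ acts on $\operatorname{Ind}N=H\otimes_{H^\geq}N$. The identity $xx'=\sum\ad(x_{(1)})(x')x_{(2)}$ shows that \eqref{eq: O} holds on all of $\operatorname{Ind}N$. The {\it Verma module} $\sM(\lambda)$ is induced from $\sR$, placed in weight $\lambda$.

As for bimodules, the action of $\CW$ splits $O$ into blocks $O_\lambda$, one for each character $\theta_\lambda$, and $\sM(\lambda)\in O_\lambda$. The product $\star$ gives functors $\HC_{\lambda,\mu}\x O_\mu\to O_\lambda$, with $(V'\otimes U_\mu)\star M=V'\otimes M$. By the tensor identity $V'\otimes\operatorname{Ind}N=\operatorname{Ind}(V'\otimes N)$, the module $V'\otimes\sM(\lambda)$ has a Verma flag in which $\sM(\mu)$ occurs $\dim V'_{\mu-\lambda}$ times.

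Put $B^\wedge=B\x_T\Spec\sR$.

\begin{Prop}\label{prop: O}
The functors $M\mapsto(\CQ_\lambda\star M)^{\fu^\geq}$ are equivalences
\[O_\lambda\cong(A_\lambda\otimes_{\hZ}k[B^\wedge])\Mod^{\check B}.\]
Together with Proposition \ref{prop: Morita}(b), they take $\star$ to the tensor product.
\end{Prop}
\begin{proof}
Let $M\in O_0$. By \eqref{eq: O}, the $\tE_\a^{\ell_\a}$ act on $M$ by zero. By \eqref{eq: base}, the weights $\beta$ of $M$ have $z_\beta=1$, so $k[T]$ acts through $\pi$. Thus $M$ is a module over $U_0\otimes_{\hZ}k[B^\wedge]$. The module $\sM(0)$ is free of rank $d$ over $k[B^\wedge]=\sR[\tF_\a^{\ell_\a}]$. The map
\[U_0\otimes_{\hZ}k[B^\wedge]\to\End_{k[B^\wedge]}\sM(0)\]
is a graded map of projective modules, and it is bijective at $g_0$ by Lemma \ref{lem: fibers}(b). By the graded Nakayama lemma it is an isomorphism.

By \eqref{eq: O}, $\Hom_{H\otimes\sR}(\sM(0),M)=M^{\fu^\geq}$. So the equivariant map $\sM(0)\otimes_{k[B^\wedge]}M^{\fu^\geq}\to M$ is bijective. Conversely, for $\CF\in\Coh^{\check B}(B^\wedge)$, the module $\sM(0)\otimes_{k[B^\wedge]}\CF$ is a quotient of $\operatorname{Ind}\CF$ and lies in $O_0$. Hence $O_0\cong\Coh^{\check B}(B^\wedge)$, with $\HC_{0,0}\cong\Coh^{\cG}(G^\wedge)$ acting by $\otimes_{\hZ}$. Finally, by Proposition \ref{prop: Morita}(a), $O_\lambda$ is the category of $\CQ_\lambda\star\CP_\lambda$-modules in $O_0$.
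\end{proof}

Let $\CE_\lambda$ be the image of $\sM(\lambda)$. We also regard it as a $\cG$-equivariant sheaf of $A_\lambda$-modules on $\tilde G^\wedge=G\x^BB^\wedge$. For $w\in W_0$ let $y_w=[\dot w,w^{-1}\eta]\in\tilde G^\wedge(\BK)$. These points lie over $\eta$ and are fixed by $T$. So the fibers $\CE_\lambda|_{y_w}$ are $\BX$-graded modules over $A_\lambda\otimes_{\hZ}\BK$.

\begin{Lem}\label{lem: E}
(a) $\CE_\lambda$ is a vector bundle. It is filtered by the line bundles attached to the characters $\nu\in\BX$, with multiplicities $\dim V_{\nu-\lambda}$.

\noindent(b) The action of $A_\lambda$ is $C_\lambda$-linear, and $A_\lambda\otimes_{C_\lambda}\BK=\End_\BK(\CE_\lambda|_{y_1})\neq0$.

\noindent(c) The graded modules $\CE_\mu|_{y_1}$, $\mu\in W_{ext}\lambda$, are simple and pairwise non-isomorphic. For $w\in W_0$ and $\nu\in\BX$ we have $\CE_{w\lambda+\nu}|_{y_1}\cong\CE_\lambda|_{y_w}\otimes\nu$.
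\end{Lem}
\begin{proof}
(a) Use the Verma flag of $\CQ_\lambda\star\sM(\lambda)=\pr_0(V\otimes\sM(\lambda))$.

(b) The ring $\sR^{W_\lambda}$ acts on $\sM(\lambda)$ through its inclusion in $\sR$. Take the fiber at $\eta$ of the Morita equivalence. By Lemma \ref{lem: fibers}(a), $(A_\lambda\otimes_{C_\lambda}\BK)\otimes\End\sZ(\eta)$ is a matrix algebra with simple module $\CE_\lambda|_{y_1}\otimes\sZ(\eta)$.

(c) On both sides of the asserted isomorphism, $f\in\sR^{W_\lambda}$ acts by $w(f)\in\BK$. So both are modules over the same factor of $A_\lambda\otimes_{\hZ}\BK$. By (b) this factor is a matrix algebra, and the left side is its simple module. By (a) and the $W$-invariance of $\ch V$, both sides have character $e^\nu w(\ch\CE_\lambda|_{y_1})$. Two gradings on the simple module differ by a shift, which the character detects. This proves the isomorphism. In the same way, the action of $\sR^{W_\lambda}$ on $\CE_\mu|_{y_1}$ determines $\mu$ modulo $\BX$, and then the character determines $\mu$.
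\end{proof}

\section{Non-commutative Springer resolution}

\subsection{Partial resolutions}
The centralizer $L$ of $g_0$ is connected and reductive, with Weyl group $W_0$ \cite{St}. Let $\check L$ be its image in $\cG$. For a parabolic subgroup $T\subset\sP\subset L$ whose Levi subgroup has Weyl group $W_\sP$, put
\[Y_\sP=(G\x^\sP\sP)\x_{T/W_0}\Spec\sS,\qquad X_\sP=\Spec(\hZ\otimes_\sS\sR^{W_\sP}).\]
The map $G\x^LL\to G$ is \'etale along the closed orbit of $[1,g_0]$ and maps it isomorphically onto the class of $g_0$. So Luna's fundamental lemma, valid in all characteristics by \cite[Theorem 6.2]{BaR}, gives $Y_L=G^\wedge$. In Example \ref{ex: integral} we have $L=G$, and this step is not needed.

\begin{Lem}\label{lem: geometry}
(a) $Y_\sP$ is regular, integral, flat over $\sS$ and projective over $G^\wedge$. It has dimension $n$ at the closed points over $g_0$.

\noindent(b) Over a dense open subset $\Sigma^\circ\subset\Spec\sS$, the map $Y_\sP\to X_\sP$ is an isomorphism and $X_\sP\to G^\wedge$ is finite \'etale.

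\noindent(c) $Y_\sP$ and $Y_{\sP'}$ are Tor-independent over $G^\wedge$. The part of $Y_\sP\x_{G^\wedge}Y_{\sP'}$ that does not lie over $\Sigma^\circ$ has dimension less than $n$ at the closed points over $g_0$.
\end{Lem}
\begin{proof}
These schemes come from the corresponding varieties for $L$ by induction to $G$ and the regular base change $\Spec\sS\to T/W_0$. The ring $\sS$ is regular, since $T/W$ is an affine space, and the fibers of $\sP\to T/W_0$ have codimension $\dim T$. This gives flatness. By Lemma \ref{lem: support}(b), each component of $Y_\sP$ meets the connected fiber $L/\sP$ over $g_0$. This proves (a).

For (b), take the locus where $W_0$ acts freely and no root of $L$ equals $1$. For (c), the variety $\tilde L_\sP\x_L\tilde L_{\sP'}$ is an image of the Steinberg variety of $L$. The latter is stratified by the varieties $L\x^{B_w}B_w$, where $B_w$ is an intersection of two Borel subgroups. Each stratum is irreducible of dimension $\dim L$ and dominates $T/W_0$. This gives the dimension bound. A fiber product of smooth varieties that has the expected dimension is Tor-independent.
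\end{proof}

\subsection{A criterion for tilting}
The next proposition adapts the argument of \cite{BKR} and \cite[\S6]{VdB}.

\begin{Prop}\label{prop: criterion}
Let $Y=Y_\sP$ and $X=X_\sP=\Spec C$. Let $A$ be a $G$-equivariant $C$-algebra, finite projective over $\hZ$. Assume that its completion $\hat A$ at $g_0$ is symmetric over $\hat\CO_{G,g_0}$ and has global dimension at most $n$. Let $\CE\neq0$ be an equivariant vector bundle on $Y$ with an equivariant algebra map $A\otimes_C\CO_Y\to\mathcal{E}nd(\CE)$ that is bijective on some fiber. Then $A=\RHom(\CE,\CE)$, and
\[F=R\Gamma(\CE\otimes-):D_{qc}(Y)\to D(A)\]
is an equivalence.
\end{Prop}
\begin{proof}
Since its target is locally free, the algebra map is an isomorphism on a dense open subset of $Y$. The left adjoint of $F$ is $F'=\CE^\vee\otimes_A^L-$.

{\it Step 1:} The functor $F'F$ is given by the kernel $\CK=\CE^\vee\boxtimes_A^L\CE$ on the Noetherian scheme $Y\x_\sS Y$. As $A$ and $Y$ are flat over $\sS$, we may represent $\CK$ by the equivariant bar complex. The counit $F'F\to\mathrm{Id}$ comes from the evaluation map $\CK\to\CO_\delta$, where $\delta$ is the diagonal.

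A resolution of $A$ by finite free $A\otimes_\sS A^{op}$-modules shows that the cohomology sheaves of $\CK$ are coherent. They vanish in positive degrees. They are supported on $Y\x_XY$, because $C$ is central in $A$. We claim that $\CK\cong\CO_\delta$. By properness and Lemma \ref{lem: support}(b), it suffices to prove this over the local ring $\Lambda$ of a closed point $(y,y')$ of $Y\x_XY$ over $g_0$, taken in $Y\x_\sS Y$.

{\it Step 2:} Regular systems of parameters at $y$ and $y'$ give $2n$ generators of the maximal ideal of $\Lambda$. The tensor product of $\CK$ with their Koszul complex is
\[\CE^\vee|_y\otimes^L_{\hat A}\CE|_{y'},\]
which lies in degrees $[-n,0]$. By Nakayama's lemma, $\CK_\Lambda$ is bounded. By the Koszul description of depth,
\[\depth\CK_\Lambda\geq2n-n=n.\]

{\it Step 3:} If $\CK_\Lambda\neq0$, let $-j\leq0$ be its lowest cohomological degree, and let $\mathfrak p$ be an associated prime of $H^{-j}(\CK_\Lambda)$. Then $\depth\CK_{\mathfrak p}=-j$. Every bounded complex with finitely generated cohomology satisfies $\depth\CK_\Lambda\leq\depth\CK_{\mathfrak p}+\dim\Lambda/\mathfrak p$, see \cite[\S A.6]{Ch}. Therefore
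\[\dim\Lambda/\mathfrak p\geq n+j.\]
By Lemma \ref{lem: geometry}, $Y\x_XY$ is the union of $\delta$ and a closed subset of dimension less than $n$ at $(y,y')$. So $j=0$ and $\mathfrak p$ is the generic point of $\delta$. Thus $\CK_\Lambda$ is a module with no other associated prime. The map to $\CO_\delta$ is surjective, and it is bijective at that point. Hence it is an isomorphism. This proves that $F'F\cong\mathrm{Id}$.

{\it Step 4:} Complete the unit map to a triangle $A\to E\to N$, where $E=FF'A=\RHom(\CE,\CE)$. The cohomology of $N$ is bounded, equivariant, finitely generated and torsion over $\hZ$. By Step 3, $F'N=0$, so $\RHom_A(N,E)=0$.

Now complete at $g_0$. The complexes $\hat N,\hat E$ are perfect over the symmetric algebra $\hat A$. So $\RHom_{\hat A}(\hat E,\hat N)$ is dual over $\hat\CO_{G,g_0}$ to $\RHom_{\hat A}(\hat N,\hat E)=0$. Thus the map $\hat E\to\hat N$ vanishes, and $\hat N[-1]$ is a direct summand of $\hat A$. As $\hat A$ is torsion free, $\hat N=0$. By Lemma \ref{lem: support}(b), $N=0$. Since $A$ generates $D(A)$ and $FF'$ commutes with direct sums, $FF'\cong\mathrm{Id}$.
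\end{proof}

\subsection{Tilting generators}

\begin{defi}\label{defi: adm}
A weight $\lambda$ is {\it admissible} if it is fixed by $W_\lambda$. In this case let $\sP_\lambda\subset L$ be the parabolic subgroup whose roots are the roots $\a^*$ of $L$ with $\<\lambda,\a^\vee\>\leq0$, and put $Y_\lambda=Y_{\sP_\lambda}$.
\end{defi}

For such $\lambda$ we have $W_{\sP_\lambda}=W_\lambda$. Every weight with $W_\lambda=1$ is admissible.

\begin{Prop}\label{prop: tilting}
If $\lambda$ is admissible, then $Y_\lambda$ carries a $\cG$-equivariant vector bundle $\CE'_\lambda$ satisfying the hypotheses of Proposition \ref{prop: criterion} with $A=A_\lambda$. If $L=G$ and $W_\lambda=1$, then $\CE_\lambda$ itself satisfies them on $\tilde G^\wedge$.
\end{Prop}
\begin{proof}
The second claim follows from Proposition \ref{prop: Morita}(c) and Lemma \ref{lem: E}.

For the first, note that replacing $(t_0,\lambda)$ by $(w\bullet t_0,w\lambda)$, $w\in W$, changes neither $A_\lambda$ nor the $G^\wedge$-scheme $Y_\lambda$. So we may assume that $\lambda$ is antidominant. Then $B\cap L\subset\sP_\lambda$, and we have a projective surjection $f:Y_{B\cap L}\to Y_\lambda$. Let $\CE$ be the pullback of $\CE_\lambda$ to $Y_{B\cap L}$. It suffices to descend $\CE$ along $f$, together with its actions.

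{\it Step 1:} Let $V'$ be the Weyl module with lowest weight $\lambda$. The tensor identity gives a surjection $V'\otimes\sM(0)\to\sM(\lambda)$. Let $N=(\CQ_\lambda\star\pr_\lambda(V'\otimes U_0))^\fu$. This is an equivariant $A_\lambda$-module, projective over $\hZ$. Proposition \ref{prop: O} gives an equivariant $A_\lambda$-linear surjection $N\otimes_{\hZ}\CO\to\CE$. It defines an equivariant map $\varphi:Y_{B\cap L}\to\mathrm{Gr}$ to the Grassmannian of quotients of $N$ over $G^\wedge$.

{\it Step 2:} The fiber of $f$ through $y_1$ is $\{y_w\mid w\in W_\lambda\}$. By Lemma \ref{lem: E}(c) and admissibility, the fibers of $\CE$ at these points are all isomorphic to the graded simple module $\CE_\lambda|_{y_1}$. By the Verma flag of $V'\otimes\sM(0)$, this module has multiplicity $\dim V'_\lambda=1$ in $N|_\eta$. So these quotients of $N|_\eta$ coincide, that is, $\varphi(y_w)=\varphi(y_1)$. The $G$-translates of the points $(y_1,y_w)$ are dense in $Y_{B\cap L}\x_{Y_\lambda}Y_{B\cap L}$ over $\Sigma^\circ$, where $f$ is finite \'etale. Hence $\varphi$ descends to $Y_\lambda$ over $\Sigma^\circ$.

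{\it Step 3:} Let $Y'\subset Y_\lambda\x_{G^\wedge}\mathrm{Gr}$ be the image of $(f,\varphi)$. By Step 2, $Y'\to Y_\lambda$ is projective and birational. By Lemma \ref{lem: E}(a), $\det\CE$ is attached to the weight $\sum_{\nu\in\BX}(\dim V_{\nu-\lambda})\nu$. This weight is $W_\lambda$-invariant, so it is a character of $\sP_\lambda$, and $\det\CE$ is trivial on the fibers of $f$. But $\det\CE$ is the pullback of an ample line bundle on $\mathrm{Gr}$. So $\varphi$ contracts every curve in a fiber of $f$, and $Y'\to Y_\lambda$ is finite. Since $Y_\lambda$ is normal, $Y'=Y_\lambda$.

Thus $\CE=f^*\CE'_\lambda$ for an equivariant locally free quotient $\CE'_\lambda$ of $N\otimes_{\hZ}\CO_{Y_\lambda}$. The action of $A_\lambda$ descends and is $C_\lambda$-linear, since both properties can be checked at the generic point.
\end{proof}

\subsection{Main results}

\begin{Thm}\label{thm: main}
For any base point and admissible weights $\lambda,\mu$, there are equivalences
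\begin{align*}
D^b(\HC_{\lambda,\mu})&\cong D^b((A_\lambda\otimes_{\hZ}A_\mu^{op})\Mod^{\cG})\\
&\cong D^b\Coh^{\cG}(Y_\lambda\x_{G^\wedge}Y_\mu)=D^b\Coh^{\check L}\big((\tilde L_{\sP_\lambda}\x_L\tilde L_{\sP_\mu})^\wedge\big).
\end{align*}
They take derived tensor products to convolutions, and they are monoidal for $\lambda=\mu$.
\end{Thm}
\begin{proof}
The first equivalence is Proposition \ref{prop: Morita}(b). It respects derived products, since the summands of the bimodules $V'\otimes U_\mu$ provide resolutions that are projective on each side, in both categories.

By Lemma \ref{lem: geometry}(c) and \cite[Theorem 1.2]{BFN}, the dg category $D_{qc}(Y_\lambda\x_{G^\wedge}Y_\mu)$ is the category of continuous $\hZ$-linear functors $D_{qc}(Y_\mu)\to D_{qc}(Y_\lambda)$, and convolution is composition. Likewise, $D(A_\lambda\otimes_{\hZ}A_\mu^{op})$ is the category of such functors $D(A_\mu)\to D(A_\lambda)$. By Propositions \ref{prop: criterion} and \ref{prop: tilting}, the functor
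\[\CK\mapsto R\Gamma\big((\CE'_\lambda\boxtimes\CE_\mu^{\prime\vee})\otimes\CK\big)\]
is therefore an equivalence compatible with composition. The construction commutes with flat base change, and the schemes, bundles and algebras involved descend to the stack $G^\wedge/\cG$. Applying it on the \v Cech nerve of $G^\wedge\to G^\wedge/\cG$ and taking the limit gives the equivariant version.

The functor is $\RHom$ out of a compact generator. So the image of $\CK$ has finitely generated total cohomology exactly when $\RHom(\CF,\CK)$ does for every perfect $\CF$. On a projective scheme over a Noetherian ring this means that $\CK$ has bounded coherent cohomology, as one sees from Beilinson's resolution on the ambient projective space. On each side, the equivariant complexes with bounded coherent cohomology form the bounded derived category of the abelian category, see \cite[\S2]{AB}.
\end{proof}

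Theorem \ref{thm: A} is the case $t_0=t_{-\rho}$, $\lambda=\mu=-\rho$. Indeed, the stabilizer of a weight in $W\ltimes\BX$ lies in $W\ltimes Q^*$, and \eqref{eq: regular} says that $\rho$ lies in an open alcove of this group. So $W_{-\rho}=1$. Translation by the central element $g_0$ identifies the completions at $g_0$ and at $1$. Theorem \ref{thm: D} follows from the next proposition.

\begin{Prop}\label{prop: all blocks}
Under the assumptions of Theorem \ref{thm: D}, every nonzero block equals $\HC_{\lambda,\mu}$ for some base point and some admissible $\lambda,\mu$.
\end{Prop}
\begin{proof}
Here $\BX=P^*=\ell P$. After translating by $t_\rho$, we may identify $\BT\to T$ with the $\ell$-th power map of $T$, with the usual action of $W$. The torsion of a root lattice modulo a sublattice spanned by roots involves only bad primes \cite[I.4]{SS}.

Let $g_0\in T$ be the image of a representative of $\theta'$, and let $L$ be its centralizer. The character group of the center of $L$ has no torsion at primes dividing $\ell$. So $g_0$ has an $\ell$-th root $t_0$ in this center. The stabilizer of $g_0$ is the Weyl group of $L$, which fixes $t_0$. Thus $t_0$ is a base point. Then $\theta'=\theta_\mu$ for some $\mu$, and $\theta=\theta_\lambda$ for some $\lambda$ because the block is nonzero.

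The group $W_\lambda$ is the stabilizer of a point of $T$, so it is generated by reflections \cite{St}. For these reflections $s_\a$ we have $\ell\mid\<\lambda,\a^\vee\>$. So $\lambda/\ell$ is integral on the sublattice of $Q^\vee$ spanned by their coroots. The obstruction to extending this functional to some $\nu\in P$ is killed by $\ell$, and its order involves only bad primes. Hence $\nu$ exists. The weight $\lambda-\ell\nu$ is admissible and has the same character as $\lambda$. The same argument applies to $\mu$.
\end{proof}

\section{Soergel bimodules}

We now keep the assumptions of Theorem \ref{thm: B} and take $t_0=t_{-\rho}$. We translate $G$ so that $g_0=1$. Thus $\sS=\sR^W$ and $\HC_\e(0,0)=\HC_{\rho,\rho}$. Put $A=A_\rho$ and $\CE=\CE_\rho$. Let $S_{aff}$ be the set of reflections in the walls of the alcove containing $\rho$, and let $\Omega\subset W_{ext}$ be the stabilizer of this alcove.

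\subsection{The category $\SB_m$}\label{ssec: SB}
Following \cite{Abe}, let $\CC$ be the category of $\sR\otimes_\sS\sR$-modules $M$, finite free over $\sS$, with a decomposition
\[M\otimes_\sR\BK=\bigoplus_{x\in W_{ext}}M_x,\qquad mf=x(f)m\quad(m\in M_x,\ f\in\sR).\]
Here $W_{ext}$ acts on $\sR$ through $W$. Morphisms are bimodule maps that preserve the decomposition. The objects are maximal Cohen--Macaulay modules, hence free over $\sR$ on each side. The product is $\otimes_\sR$, with degrees multiplied.

Let $\sR_x$ be the rank one object in degree $x$. For $s\in S_{aff}$, let $\mathsf{BS}_s=\sR\otimes_{\sR^s}\sR$, with its two generic components in degrees $1$ and $s$. Note that $\sR$ is free over $\sR^s$, because $G$ is simply connected.

\begin{defi}
$\SB_m\subset\CC$ is the full subcategory generated by $\mathsf{BS}_s$ $(s\in S_{aff})$ and $\sR_\omega$ $(\omega\in\Omega)$ under products, direct sums and direct summands.
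\end{defi}

\subsection{Restriction functor}
We use the following facts from \cite{St}. The set $G^{reg}$ of regular elements is open, with complement of codimension at least $2$. It is smooth over $T/W$, and each of its elements lies in finitely many Borel subgroups. The Steinberg section meets each regular conjugacy class once.

By Zariski's main theorem, $Y_\sP\to X_\sP$ is therefore an isomorphism over $G^{reg}$. Let $\sigma:\Spec\sS\to G^\wedge$ be the Steinberg section, and let $J$ be its stabilizer in $\cG\x\Spec\sS$. The action map from $\cG\x\Spec\sS$ to the regular locus of $G^\wedge$ is faithfully flat, being the base change of an equidimensional surjection of smooth varieties. Hence $J$ is flat, and equivariant sheaves on the regular locus are representations of $J$.

Let $\Rep_J$ be the category of $\sR\otimes_\sS\sR$-modules, finite free over $\sS$, with a commuting action of $J$. The fiber of $\tilde G^\wedge$ over $\sigma$ is $\Spec\sR$, and its generic point is conjugate to $y_1$. This identifies $J_\BK$ with $\check T_\BK$, and the Galois group $W$ acts on its characters in the usual way. For $M\in\Rep_J$ and $x:\lambda\mapsto w\lambda+\nu$ in $W_{ext}$, put
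\[M_{x^{-1}}=\{m\in M\otimes_\sR\BK\text{ of weight }\nu\mid fm=m\,w(f)\text{ for all }f\in\sR\}.\]
If $m,m'$ have data $(w,\nu)$ and $(w',\nu')$, then $m\otimes m'$ has data $(w'w,w'\nu+\nu')$. So we get a monoidal functor $\Rep_J\to\CC$. It is fully faithful: since $J$ is flat, equivariance of a map can be checked over $\BK$. Compare \cite[\S2]{BR1}.

By Propositions \ref{prop: criterion} and \ref{prop: tilting}, $\sigma^*A=\End_\sR(\CE_\sigma)$, where $\CE_\sigma$ is the restriction of $\CE$ to $\Spec\sR$. Suppose that $M\in\HC_{\rho,\rho}$ is a summand of some $V'\otimes U_\rho$. The corresponding $A$-bimodule $N$ is projective over $\hZ$. Put
\[\BV(M)=\CE_\sigma^\vee\otimes_A\sigma^*N\otimes_A\CE_\sigma\in\Rep_J\subset\CC.\]

\begin{Lem}\label{lem: V}
(a) The functor $\BV$ is monoidal and fully faithful.

\noindent(b) The dimension of $\BV(M)_{x^{-1}}$ is the multiplicity of $\sM(x\rho)$ in any Verma flag of $M\star\sM(\rho)$.
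\end{Lem}
\begin{proof}
(a) Restriction to the regular locus is fully faithful on vector bundles, by Hartogs' lemma. The next two steps are monoidal equivalences, by descent and by Morita theory.

(b) Since $A\otimes_{\hZ}\BK=\prod_w\End(\CE|_{y_w})$, we have
\[(N\otimes_A\CE)|_{y_1}=\bigoplus_w\CE|_{y_w}\otimes_\BK\big(\CE^\vee|_{y_w}\otimes_AN\otimes_A\CE|_{y_1}\big).\]
So $\dim\BV(M)_{x^{-1}}$ is the multiplicity of $\CE|_{y_w}\otimes\nu$ in this fiber. Now apply Proposition \ref{prop: O} and Lemma \ref{lem: E}(c).
\end{proof}

\subsection{Translation bimodules}

\begin{Lem}\label{lem: walls}
For each $s\in S_{aff}$ there is a weight $\mu_s$ in the closed alcove whose stabilizer is $\{1,s\}$. The algebra $\sigma^*A_{\mu_s}$ is a matrix algebra over $\sR^s$.
\end{Lem}
\begin{proof}
For a finite simple reflection take $\rho-\omega_i$. An affine wall has the equation $\<\cdot,\beta^\vee\>=\ell_\beta$ for a dominant root $\beta$. Write $\beta^\vee=\sum m_i\a_i^\vee$. We need to express $c=\ell_\beta-\sum m_i\geq1$ as a nonnegative integral combination of the $m_i$. This is possible if some $m_i=1$. Otherwise the simple factor has type $E_8$, $F_4$ or $G_2$, all its $\ell_\a$ are equal, and $2,3$ occur among the $m_i$. Then only $c=1$ fails, in which case $\e^2$ has order $30$, $12$ or $6$ respectively. The first case is excluded, and in the other two the $\ell_\a$ are not equal.

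Let $s_\a$ be the image of $s$ in $W$. Choose $\nu\in P^*$ with $\<\mu_s-\nu,\a^\vee\>=0$. The point $t_0t_\nu$ is fixed by $W$, so it is a base point. For this base point, $\mu_s-\nu$ is admissible and has character $\theta_{\mu_s}$. Let $A'$ be the corresponding algebra. By Propositions \ref{prop: criterion} and \ref{prop: tilting}, $A'$ is Azumaya over the part of $\Spec C_{\mu_s}$ lying over $G^{reg}$; here the two base schemes are identified by $\tau_\nu$.

By Proposition \ref{prop: Morita}(a), both $A_{\mu_s}\otimes_{\hZ}U_0$ and $A'\otimes_{\hZ}U_\nu$ are Morita equivalent to $U_{\mu_s}$. Over a neighborhood of $g_0$ the algebras $U_0,U_\nu$ are Azumaya, so the Azumaya loci of $A_{\mu_s}$ and $A'$ agree there. These loci are $G$-stable, and the translates of the neighborhood cover $G^\wedge$ by Lemma \ref{lem: support}(b). So the loci agree everywhere. Thus $\sigma^*A_{\mu_s}$ is Azumaya over the complete local ring $\sR^s$, and hence split.
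\end{proof}

For $\lambda,\mu$ in the closed alcove, put $P_{\mu,\lambda}=\pr_\mu(V'\otimes U_\lambda)$, where $V'$ is the indecomposable tilting module with extreme weight $\mu-\lambda$. Define
\[\Theta_s=P_{\rho,\mu_s}\star P_{\mu_s,\rho}\quad(s\in S_{aff}),\qquad\Theta_\omega=P_{\omega\rho,\rho}\quad(\omega\in\Omega).\]
These objects lie in $\Hilt_\e(0,0)$, because tensor products of tilting modules are tilting. By \cite[II.7.7]{J}, if $\nu$ is a weight of $V'$ and $\lambda+\nu$ lies in the orbit of $\mu$, then $\nu$ is extreme and $\lambda+\nu$ is conjugate to $\mu$ under the stabilizer of $\lambda$. Hence, for all $x\in W_{ext}$,
\begin{equation}\label{eq: wall crossing}
\begin{gathered}
\Theta_\omega\star\sM(x\rho)=\sM(x\omega\rho),\\
\Theta_s\star\sM(x\rho)\text{ has a Verma flag with factors }\sM(x\rho),\ \sM(xs\rho).
\end{gathered}
\end{equation}

\begin{Prop}\label{prop: images}
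$\BV(\Theta_\omega)\cong\sR_{\omega^{-1}}$ and $\BV(\Theta_s)\cong\mathsf{BS}_s$.
\end{Prop}
\begin{proof}
By Lemma \ref{lem: V}(b) and \eqref{eq: wall crossing}, $\BV(\Theta_\omega)$ has rank one and degree $\omega^{-1}$, while $\BV(\Theta_s)$ has rank two and degrees $1,s$. This proves the first claim.

By Lemma \ref{lem: walls} and Morita theory, $\BV(\Theta_s)=M\otimes_{\sR^s}M'$ for an $(\sR,\sR^s)$-bimodule $M$ and an $(\sR^s,\sR)$-bimodule $M'$. Both are free over $\sS$, hence over $\sR$, say of ranks $a$ and $b$. Their product has rank $2ab$ over $\sR$, so $a=b=1$. Thus $\BV(\Theta_s)$ is a cyclic bimodule. Being torsion free, it is the coordinate ring of the union of the graphs of $1$ and $s$. The same is true of $\mathsf{BS}_s$, and the degrees agree.
\end{proof}

\subsection{Main results}

\begin{Thm}\label{thm: Soergel}
The functor $\BV$ restricts to a monoidal equivalence $\Hilt_\e(0,0)\cong\SB_m$. The natural functor $K^b(\Hilt_\e(0,0))\to D^b(\HC_\e(0,0))$ is a monoidal equivalence.
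\end{Thm}
\begin{proof}
Let $\CH\subset\Hilt_\e(0,0)$ be generated by the $\Theta_s$ and $\Theta_\omega$ under products, sums and summands. By Lemma \ref{lem: V}(a) and Proposition \ref{prop: images}, $\BV$ identifies $\CH$ with $\SB_m$.

{\it Step 1:} As in \cite[\S7]{Vu}, let $V_1,V_2$ be tilting modules. In the category of equivariant right $U_\rho$-modules, adjunction and flatness give
\[\Ext^i(V_1\otimes U_\rho,V_2\otimes U_\rho)=\Ext^i_{\Rep(\cU)}(V_1,V_2\otimes U)\otimes_\CW\sR.\]
This vanishes for $i>0$, since $U$ has a good filtration. So $K^b(\Hilt_\e(0,0))\to D^b(\HC_{\rho,\rho})$ is fully faithful. It is monoidal because these bimodules are projective on each side.

{\it Step 2:} By Proposition \ref{prop: O}, the derived functor $\Psi$ of $-\star\sM(\rho)$ is $N\mapsto N\otimes_A^L\CE$. It takes $D^b(\HC_{\rho,\rho})$ to $D^b(O_\rho)$: the Tor sheaves in degrees above $n$ vanish over $g_0$, hence everywhere by equivariance. Its right adjoint is $R\Gamma(-\otimes\CE^\vee)$. The unit is an isomorphism, because $R\Gamma(\CE\otimes\CE^\vee)=A$. So $\Psi$ is fully faithful.

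{\it Step 3:} The Verma modules generate $D^b(O_\rho)$ as a triangulated category. Indeed, every object of $O$ is a quotient of some $\operatorname{Ind}(N\otimes\sR)$ with $N$ finite dimensional, and this module has a Verma flag. The ring $H^<\otimes\sR$ has finite global dimension, by the filtration in \ref{F1}. So after finitely many steps the kernel $M$ is projective, hence graded free, over $H^<\otimes\sR$. For a maximal weight $\mu$ of $M$, the map $\sM(\mu)\otimes_\sR M_\mu\to M$ is injective with free cokernel. By induction on the rank, $M$ has a Verma flag.

{\it Step 4:} The full triangulated subcategory $\Psi(K^b(\CH))$ contains $\sM(\rho)$ and is stable under all $\Theta_s$ and $\Theta_\omega$. By \eqref{eq: wall crossing}, it contains every Verma module in $O_\rho$. Steps 2 and 3 now give $K^b(\CH)=D^b(\HC_{\rho,\rho})$. By Step 1, each object of $\Hilt_\e(0,0)$ is homotopy equivalent to a complex over $\CH$. It is then a summand of the degree zero term, so $\CH=\Hilt_\e(0,0)$.
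\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: C}]
Choose a large prime $\ell\neq p$ and a root of $\e$ of order $\ell$, so that $\cG=G$. Theorems \ref{thm: A} and \ref{thm: B} give $D^b\Coh^G(\St_m^\wedge)\cong K^b(\SB_m)$.

Under the stated assumptions, \cite[\S1.6, Theorem 1.5]{BR2} gives a monoidal equivalence $\mathsf D^\wedge_{\mathrm{I_u},\mathrm{I_u}}\cong K^b(\mathsf{SRep})$. Here $\mathsf{SRep}\subset\Rep_J$ is generated under products, sums and summands by the following objects \cite[\S3]{BR2}. The object $\mathcal M_x$ is the graph of the finite part of $x$, on which $J$ acts by the translation part; one takes $x\in\Omega$. For finite $s$, the object $\mathcal B_s$ is $\sR\otimes_{\sR^s}\sR$ with trivial action. For affine $s=xs'x^{-1}$ with $s'$ finite, $\mathcal B_s=\mathcal M_x\otimes\mathcal B_{s'}\otimes\mathcal M_{x^{-1}}$.

The fully faithful monoidal functor $\Rep_J\to\CC$ takes these objects to $\sR_x$ and $\mathsf{BS}_s$. Depending on sign conventions, one may have to regrade by the automorphism of $W_{ext}$ that is $-1$ on $\BX$ and the identity on $W$; this is a monoidal autoequivalence of $\CC$. Hence $\mathsf{SRep}\cong\SB_m$.
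\end{proof}

\end{document}
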